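# The Bernstein theorem for Willmore surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every entire Willmore graph in $\mathbb R^3$ is a plane, with no assumption on energy, growth, slope or symmetry. More generally, a complete Willmore surface that meets each vertical line at most once is a plane or a cylinder over Euler's rectangular elastica.

## 1. Introduction

Let $\Sigma\subset\mathbb R^3$ be a surface with position vector $X$, unit normal $\nu$, shape operator $A=d\nu$, Gauss curvature $K$ and mean curvature $h=\frac12\operatorname{tr}A$. Put $\mathring A=A-h\,\mathrm{Id}$. The surface is *Willmore* if
$$Lh=0,\qquad L=\Delta+|\mathring A|^2 .$$
Minimal surfaces are Willmore, and by Bernstein's theorem entire minimal graphs are planes. The Bernstein problem for the Willmore equation asks whether entire Willmore graphs are planes.

Lamm and Metzger [LM, Appendix] proved that a complete Willmore surface with positive mean curvature is a round sphere. This settles the problem when $h$ does not change sign. Otherwise the answer was known under each of the following assumptions:

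- $\int|A|^2<\infty$, or dependence on one variable only (Chen–Lamm [CLa]);
- $\int h^2<\infty$ (Luo–Sun [LS]);
- radial symmetry (Chen–Li [CLi]);
- bounded slope together with $K\ge0$ (Wu [Wu], who records the general problem as open);
- $\limsup_{|X|\to\infty}|X||A|$ sufficiently small (Li–Yin [LY], 2026).

To my knowledge even the case of bounded slope was open.

The difficulty is a borderline example. Let $u''=-2u^3$, $u(0)=0$, $u'(0)=1$. The surface
$$(\sigma,\tau)\mapsto\Big(\int_0^\sigma u^2,\ \tau,\ u(\sigma)\Big),\qquad \nu=(-u',0,u^2),\quad h=u,\tag{1.1}$$
is Willmore. We call its images under similarities *elastica cylinders*, and their profile curves *elasticae*. An elastica is a periodic continuous graph over its axis. At its inflection points the normal is parallel to the axis, in alternating directions. So (1.1) is a smooth surface and the graph of a continuous function on $\mathbb R^2$ (see [Wu]). Its wrinkles can be made arbitrarily fine by scaling.

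**Theorem 1.** *Let $\Sigma\subset\mathbb R^3$ be a smooth, complete, connected Willmore surface that meets every vertical line at most once. Then $\Sigma$ is a plane or an elastica cylinder.*

**Corollary 2.** *Let $f$ be a smooth function on a domain $U\subset\mathbb R^2$ whose graph is Willmore.*

1. *If $U=\mathbb R^2$, or more generally if the graph is complete, then $f$ is affine.*
2. *If $U$ is the disc of radius $R$ about $0$ and $|Df|\le M$, then $|D^2f(0)|\le C(M)/R$.*

Part 1 follows because an elastica cylinder has a pair of opposite normals. If part 2 failed, rescaling at maximum points of $|A|$ times the distance to the boundary of $\{|x|\le R/2\}$ would produce a non-affine entire solution.

**Outline.** The conservation law for vertical translations defines a nonnegative measure $\mu$ on $\{h=0\}$, which is the divergence of an explicit vector field $V$. Section 3 shows that blow-up limits with $\mu=0$ are planes or elastica cylinders. Sections 4 and 5 show that $V$, although large in finely wrinkled regions, cancels there to all orders. Section 6 shows that any other graph carries a definite amount of $\mu$ at a natural scale. Section 7 shows that a ball of radius $R$ has $\mu$-measure at most $C/R$, a contradiction.

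The conservation law is well known (see [DD]), and Bergner and Jakob [BJ] exploited graph-type conditions on bounded domains with $h=0$ on the boundary. Our local models are Möbius images of Willmore cones, studied in [Wu]. They are hyperbolic minimal surfaces continued across the ideal boundary, as in [BB]. Lemma 6 uses the compactness method in the spirit of [AL], and Section 7 uses polar coordinates as in [Po].

## 2. The flux measure

We write $B(x,t)$ for intrinsic balls, $D_t$ for discs about $0$ in $\mathbb R^2$, and $\pi$ for the projection to the $(x_1,x_2)$-plane.

Willmore surfaces are real analytic [Mo]. A bound for $|A|$ on a ball bounds all derivatives of $A$ on smaller balls: apply elliptic estimates alternately to $Lh=0$ and to the prescribed mean curvature equation. So pointed sequences with locally bounded curvature subconverge smoothly.

For a unit vector $e$ put $X_e=X\cdot e$, $\nu_e=\nu\cdot e$ and $Y_e=\nu_e-hX_e$. From $\Delta X=-2h\nu$ and $\Delta\nu=2\nabla h-|A|^2\nu$ we get, on a Willmore surface,
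$$\nabla Y_e=\mathring A\nabla X_e-X_e\nabla h,\qquad LY_e=0.\tag{2.1}$$
Hence the field
$$T_e=Y_e\nabla h-h\nabla Y_e=\nu_e\nabla h-h\mathring A\nabla X_e$$
is divergence free.

A *graph* will mean a connected surface on which $\pi$ is injective. By invariance of domain it can be oriented so that $v:=\nu_3\ge0$. The area formula gives
$$\int_{\pi^{-1}(U)}v\le|U|\qquad(U\subset\mathbb R^2).\tag{2.2}$$
Define
$$V=\operatorname{sgn}(h)\,T_3,\qquad \mu=v\,|\nabla h|\,\mathcal H^1|_{\{h=0\}}\ \ge0 .$$
The divergence theorem on $\{h>0\}$ and $\{h<0\}$ gives
$$\operatorname{div}V=2\mu.\tag{2.3}$$
The measure $\mu$ scales like an inverse length.

## 3. Surfaces without flux

Let $\mathcal G$ be the class of complete connected immersed surfaces of bounded curvature that are pointed smooth limits of complete Willmore graphs. On such a surface $v\ge0$ and $\pi$ is injective on $\{v>0\}$, so (2.2) holds.

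**Proposition 3.** *If $\Sigma\in\mathcal G$ and $\mu=0$, then $\Sigma$ is a plane or an elastica cylinder.*

*Proof.* If $v\equiv0$, then $\Sigma$ is a vertical cylinder over a curve with $2\kappa''+\kappa^3=0$. Such a curve is a line or an elastica. So assume that $\Sigma$ is not a plane and that $v\not\equiv0$. Then $\{v>0\}$ is dense.

We have $h\not\equiv0$, since a complete minimal surface whose normals omit an open set is a plane [Os]. Also $h$ has zeros, by the theorem of Lamm and Metzger quoted above, whose proof is intrinsic and applies to immersions.

A *limit along* $p_j\in\Sigma$ is a subsequential limit of $(\Sigma-X(p_j),p_j)$. It lies in $\mathcal G$ and has $\mu=0$.

**Step 0: limit curves.** Disjoint paths in $\Sigma$ are uniform limits of paths with disjoint projections. So their projections cannot *cross*, that is, have nonzero intersection number mod 2.

Suppose $p_j$ diverges in $\Sigma$ while $\pi(p_j)$ converges, and translate only vertically. By (2.2) a limit has $v\equiv0$. It is therefore $E\times\mathbb R$, with $E$ a line or an elastica. We call $E$ a *limit curve*. Its compact arcs are limits of projections of paths lying outside any given compact set. Hence, for one component $O_E$ of $\mathbb R^2\setminus E$,
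$$E\subset\overline{\pi(\Sigma)}\subset\overline{O_E}.\tag{3.1}$$
Interior points of $\pi(\Sigma)$ lie in $O_E$.

We claim that $T_e$ has zero flux across each simple closed curve $c$. Approximate $c$ by curves $c_j$ in the approximating graphs. Consider the part of the $j$th graph lying over the closed region bounded by $\pi(c_j)$. If it is compact for infinitely many $j$, the divergence theorem proves the claim. Otherwise it contains points at every distance from $c_j$. In the limit we get divergent points $p_k\in\Sigma$ with all $\pi(B(p_k,k))$ in a fixed bounded set. This gives a bounded limit curve, which is impossible.

Thus $T_e=\nabla^\perp\Phi_e$ for a function $\Phi_e$ on $\Sigma$.

**Step 1: nodal curves.** Away from isolated points, $\{h=0\}$ consists of arcs on which $\nabla h\ne0$. At least four arcs issue from each exceptional point [Ch].

On these arcs $v=0$. Since $v\geq0$, also $Ae_3=\nabla v=0$, and $h=0$ then gives $A=0$. So along each arc $\nu$ is constant and horizontal, and the arc lies in its tangent plane.

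Near a zero $p$ of $h$, choose horizontal coordinates with $X(p)=0$ and $\nu(p)=e_1$. Write $\Sigma$ as $x_1=f(x_2,x_3)$. Then $f_3\le0$, $f_3\not\equiv0$, and $f=0$ on the nodal set.

No nodal arc is vertical. Otherwise, after a translation, $f=x_2^3g$, and $f_3\le0$ forces $f_3=O(x_2^4)$. But $f_3$ solves the linearized equation, which is analytic, elliptic and of order four. Uniqueness for the Cauchy problem would give $f_3\equiv0$.

By monotonicity and analyticity, all but finitely many nearby vertical lines contain at most one zero of $f$. So only two arcs issue from $p$, and $x_2$ is strictly monotone along their union.

Therefore $\nabla h\neq0$ on $\{h=0\}$. Each component $\gamma$, called a *nodal curve*, lies in a vertical plane and projects injectively onto an open interval $I$ of a line.

Near $\gamma$ we have $f=n^3g$ and $h=-3gn+O(n^2)$, where $n$ is the signed distance to $\gamma$ and $g\ne0$. Hence
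$$(X-X(p))\cdot\nu(p)\ \text{ and }\ h\ \text{ have opposite signs near }\gamma .\tag{3.2}$$
Also $f$ is strictly decreasing in $x_3$ there, so $I$ lies in the interior of $\pi(\Sigma)$.

**Step 2: the nodal planes are parallel.** Let $\gamma\subset\{x_1=t\}$. At a finite endpoint of $I$ we obtain a limit curve $E$, tangent to $I$ and with zero curvature at that point. Since $I\subset O_E$, it is not a line. So it is an elastica with axis parallel to $e_1$. We claim:

(S) *Every path in $\Sigma$ from $\{X_1<t\}$ to $\{X_1>t\}$ meets $\gamma$.*

We may assume $v>0$ at the ends of the path. Extend $I$ to a properly embedded curve $\Gamma$ as follows. At a finite lower endpoint, attach the left half of its limit curve. At a finite upper endpoint, attach the right half of its limit curve. By (3.1), $\Gamma$ separates the projections of the two ends of the path. If the path missed $\gamma$, each compact arc of $\Gamma$ would be a limit of projections of paths disjoint from it. This contradicts Step 0 and proves (S).

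Suppose two nodal curves lie in non-parallel planes. By (S), neither projects onto a full line. They then give limit elasticae with non-parallel axes, contradicting (3.1).

So we may assume that all nodal planes have the form $\{x_1=t\}$. By (S) and (3.2), different nodal curves lie in different planes.

Let $\Omega$ be a component of $\{h>0\}$. By (S) and (3.2), it has at most two boundary curves: one at $\sup_\Omega X_1$ with $\nu=e_1$, and one at $\inf_\Omega X_1$ with $\nu=-e_1$.

**Step 3: both boundary curves are present.** Suppose that $\partial\Omega=\gamma$, say with $X_1=0$ and $\nu=e_1$ on $\gamma$. By (S), $\{X_1<0\}\subset\Omega\subset\{X_1\le0\}$.

The inflection points of a limit elastica are limits of projected nodal points. Such an elastica would have axis $e_1$ and would give nodal points with $X_1<0$. So all limit curves are lines, and $I$ is a full line.

Put $b=\inf X_1\in[-\infty,0)$. By (3.1), a limit curve arising from points of $\overline\Omega$ can only be $\{x_1=b\}$. Thus $\phi\circ\pi$ has compact support in $\overline\Omega$ whenever $\phi\in C_c^\infty(\{x_1>b\})$.

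Take $\phi\ge0$ and $\theta(t)=\max(-2R,\min(t-R,0))$. Integrate $\operatorname{div}(\phi\,\theta(X_3)\nabla X_3)$ over $\Omega$. We have $\theta\,\Delta X_3=-2\theta hv\ge0$ and $|\nabla\phi\cdot\nabla X_3|\le v|D\phi|$, so
$$\int_{\Omega\cap\{|X_3|<R\}}\phi\,(1-v^2)\le2R\int_{\mathbb R^2}|D\phi|+2R\int_I\phi .$$
Let $\phi$ approximate the indicator of $D_R\cap\{x_1>b\}$ and use (2.2). This shows that $\Omega\cap\{|X|<R\}$ has area at most $CR^2$. Logarithmic cutoffs in the intrinsic distance therefore give compactly supported $\chi_k\to1$ with $\int_\Omega|\nabla\chi_k|^2\to0$.

The function $Y_1=\nu_1-hX_1$ satisfies $Y_1\ge-1$ in $\Omega$. On $\gamma$ we have $Y_1=1$ and $\nabla Y_1=0$. For $y=\max(-Y_1,0)$, the equations $Lh=LY_1=0$ give
$$\int_\Omega h^2|\nabla(\chi_ky/h)|^2=\int_\Omega\big(|\nabla(\chi_ky)|^2-|\mathring A|^2\chi_k^2y^2\big)=\int_\Omega y^2|\nabla\chi_k|^2\to0 .$$
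So $y/h$ is constant, and it vanishes near $\gamma$. Thus $Y_1\geq0$, and $Y_1>0$ by the maximum principle.

Testing $LY_1=0$ with $\chi_k^2/Y_1$ now gives $\int_\Omega|\mathring A|^2\chi_k^2\le\int_\Omega|\nabla\chi_k|^2\to0$. So $\Sigma$ is totally umbilic and $h$ has a zero. Then $\Sigma$ is a plane, a contradiction.

Write $\partial\Omega=\gamma_1\cup\gamma_2$, with $\gamma_i\subset\{x_1=t_i\}$, $t_1<t_2$, and $I_i=\pi(\gamma_i)$. Then $\Omega$ lies in the slab between the two planes.

**Step 4: no limit along points of $\overline\Omega$ is a plane.** We first record what limits can look like.

A non-planar limit is a vertical elastica cylinder or is covered by Steps 1–3. In both cases its base point lies in the closure of a component $\Omega'$ of $\{h>0\}$ with two regular boundary curves. These have opposite normals, so they are limits of $\gamma_1$ and $\gamma_2$. By (3.2), paths of bounded length through the base points then traverse a slightly wider slab.

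A planar limit has normal $\pm e_1$, because it contains a limit of boundary points or lies in a slab.

Suppose a limit along $p_j\in\overline\Omega$ is a plane. Then $p_j$ lies on longer and longer, nearly straight arcs in the direction $e_2$. Fix a path $c_0$ traversing a slightly wider slab. If $X_2(p_j)$ is bounded, the arcs are eventually disjoint from $c_0$ and their projections cross $\pi(c_0)$. This is impossible.

So we may assume $X_2(p_j)\to+\infty$. By (3.1), $I_1$ and $I_2$ are unbounded above. For large generic $y$, follow the curve $\{X_2=y\}\cap\overline\Omega$ from its unique point on $\gamma_1$.

This curve must reach $\gamma_2$. Otherwise it diverges and gives a limit curve $E$ through a point of $[t_1,t_2]\times\{y\}$. The curve $E$ is not a line, since both ends of this segment lie in $O_E$. It is not an elastica, since $\pi(c_0)$ would have to lie above it.

So there are $q_j\in\Omega$ with $\nu_1(q_j)=0$ and $|X_2(q_j)-X_2(p_j)|\le1$. A limit along $q_j$ is non-planar. Hence $d(p_j,q_j)\to\infty$, and paths of bounded length through $q_j$ traverse a wider slab. Their projections cross those of the long arcs through $p_j$, a contradiction.

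By compactness, $d(\cdot,\partial\Omega)$ is bounded on $\Omega$. Likewise, $h$ has a positive lower bound on $\Omega\cap\{d(\cdot,\partial\Omega)\ge c\}$ for each $c>0$.

**Step 5: conclusion.** For $e\perp e_1$ the field $T_e$ vanishes on $\partial\Omega$, so $\Phi_e$ is constant on each $\gamma_i$. The difference of the two constants is linear in $e$. Choose a unit vector $e\perp e_1$ for which it vanishes, and normalize $\Phi_e=0$ on $\partial\Omega$.

By Step 4, $\Phi_e$ is bounded on $\Omega$. Since $T_e=-h^2\nabla(Y_e/h)$, it solves $\operatorname{div}(h^{-2}\nabla\Phi_e)=0$. If $\sup_\Omega|\Phi_e|>0$, a limit along a maximizing sequence violates the strong maximum principle in $\Omega'$.

So $Y_e/h$ is constant. After a translation, $\nu_e=hX_e$ on $\Sigma$. This says that $\Sigma$ is minimal for the hyperbolic metrics on $\{\pm X_e>0\}$. By (2.1), $\mathring A\nabla X_e=X_e\nabla h$. Hence $X_e=0$ on $\partial\Omega$, and $\gamma_1,\gamma_2$ are parallel lines.

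On $\{X_e=0\}$ we have $|\nabla X_e|=1$ and $A=h\,\mathrm{Id}$. Since the curvature is bounded, a component of this set inside $\Omega$ stays a definite distance from $\partial\Omega$. So $h\ge c$ on it, and $\nu$ runs through the whole unit circle of $e^\perp$. As $v\ge0$, this forces $v=0$ along the component. Then $\nabla v=0$ there, whereas $|\nabla v|=h$. So there is no such component, and we may assume $X_e>0$ in $\Omega$. The same holds in each limit $\Omega'$, because $|\nabla X_e|=1$ at zeros of $X_e$.

Take the arch of the elastica cylinder in $\{X_e>0\}$ bounded by $\gamma_1\cup\gamma_2$. It is convex, and it is hyperbolically minimal by (1.1). Its dilates about the line midway between $\gamma_1$ and $\gamma_2$ foliate the half-space.

The dilation factor of the leaf through a point is bounded on $\Omega$ and equals $1$ on $\partial\Omega$. If its supremum or infimum differed from $1$, some limit $\Omega'$ would touch another leaf from one side at an interior point. This contradicts the maximum principle. So $\Omega$ lies in the arch, and analyticity finishes the proof. ∎

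## 4. Models for wrinkled regions

### The family

Let $\mathbf a=(a_2,a_3)$ be small and $a=|\mathbf a|$. Put
$$g_a=\cos^2(ax_3)\,dx_1^2+dx_2^2+dx_3^2,\qquad z=\frac{\sin ax_3}{a},$$
$$\alpha(t)=\cosh at+a_2\frac{\sinh at}{a},\qquad W=\alpha(x_2)+a_3z .$$
These are analytic in $\mathbf a$, including at $\mathbf a=0$.

The metric $W^{-2}g_a$ is flat. To check this, scale to $a=1$. Then $g_1$ is the metric $|y|^{-2}|dy|^2$ of $S^2\times\mathbb R=\mathbb R^3\setminus\{0\}$, and
$$|y|W=\tfrac{1+a_2}2|y|^2+a_3y_3+\tfrac{1-a_2}2 .$$
This is a constant or a multiple of some $|y-y_0|^2$.

Let $\Psi_{\mathbf a}:\{|x|<c/a\}\to\mathbb R^3$ be the developing map with $\Psi_{\mathbf a}(0)=0$ and $d\Psi_{\mathbf a}(0)=\mathrm{Id}$. It is smooth in $\mathbf a$. Identifying $\mathbf a$ with $(0,a_2,a_3)$,
$$\Psi_{\mathbf a}(x)=n\Psi_{n\mathbf a}(x/n),\qquad \Psi_{\mathbf a}(x)=x-(\mathbf a\cdot x)x+\tfrac12|x|^2\mathbf a+O(a^2).\tag{4.1}$$

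Let $u''=-a^2u-2u^3$, $u(0)=0$, $u'(0)=1$, and let $P$ be the first positive zero of $u$. Then $u(\sigma+P)=-u(\sigma)$. The words *periodic* and *antiperiodic* will refer to this shift by $P$. Consider the surface
$$x_1=\int_0^\sigma\frac{u^2}{1-a^2u^2},\qquad x_2=\tau,\qquad z=u(\sigma).$$
In $g_a$ it has induced metric $d\sigma^2+d\tau^2$ and satisfies $\partial_\nu z=u^2$. Its principal curvatures are $2u$ and $0$. In particular it is minimal for $z^{-2}g_a$.

Let $F_{\mathbf a}(\sigma,\tau)$ be its image under $\Psi_{\mathbf a}$. This surface has metric $W^{-2}(d\sigma^2+d\tau^2)$ with $W=\alpha+a_3u$. Its principal curvatures are $2uW-a_3u^2$ and $-a_3u^2$. Therefore
$$h=\alpha(\tau)u(\sigma),\qquad |\mathring A|^2=2u^2W^2,\qquad K=-a_3u^3(2\alpha+a_3u).\tag{4.2}$$
So $F_{\mathbf a}$ is Willmore, and $A=0$ on its nodal lines $\sigma\in P\mathbb Z$. The surface $F_0$ is (1.1).

A *model* is a map $F=S\circ F_{\mathbf a}(\cdot+\sigma_0,\cdot)$, where $|\sigma_0|\le2P$ and $S$ is a similarity. The ratio of $S$ is the *scale* of $F$. Translating or reflecting $\sigma$ or $\tau$ gives another model with the same $a$. For $\tau$-translations this uses the identity $a^2\alpha^2-\alpha'^2=a_3^2$.

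At $F_0$, the normal variations produced by the ten parameters $(S,\mathbf a,\sigma_0)$ span the eight-dimensional space with basis
$$u',\ \ u^2,\ \ x_1u^2+uu',\ \ u^3-x_1u',\ \ \tau u',\ \ \tau u^2,\ \ \tau(u^3-x_1u'),\ \ \tau^2u^2+(\text{a function of }\sigma).\tag{4.3}$$
The two remaining directions slide the base point along the surface.

### The conformal Gauss map

Give $\mathbb R^5$ the quadratic form $y_1^2+y_2^2+y_3^2-2y_4y_5$, and put
$$Y=\big(\nu-hX,\ h,\ \tfrac12h|X|^2-X\cdot\nu\big).$$
We use the following classical facts [Br]. Möbius transformations act linearly on $Y$. We have $\langle dY,dY\rangle=\frac12|\mathring A|^2g$. On a Willmore surface $LY=0$. Thus, in conformal coordinates,
$$Y_{\sigma\sigma}+Y_{\tau\tau}+2\langle Y_\tau,Y_\tau\rangle Y=0.\tag{4.4}$$

Let $Y^0$ be this map for $F_{\mathbf a}$. Under $\Psi_{\mathbf a}$, the translations in $x_1,x_2$ and the reflection in $\{z=0\}$ become Möbius transformations. The reflection fixes $Y^0$, by minimality for $z^{-2}g_a$. So $Y^0$ lies in a hyperplane.

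The shift $\sigma\mapsto\sigma+P$ is induced by this reflection and an $x_1$-translation, followed by reversal of the normal. Hence
$$Y^0=e^{\sigma M_1+\tau M_2}\,\mathsf y(\sigma),\qquad \mathsf y\text{ antiperiodic}.\tag{4.5}$$
Here $M_1,M_2\in\mathfrak{so}(4,1)$ commute, and everything is smooth in $\mathbf a$. At $\mathbf a=0$ we have $M_2y=-(0,y_4,0,0,y_2)$, and $M_1y$ is a multiple of $(y_4,0,0,0,y_1)$.

### Distance from the family

Say that $(\Sigma,x)$ is *$(\omega,n)$-close* to a model $F$ of scale $\ell$ if there is a map $\iota:D_n\to\Sigma$ with
$$\iota(0)=x,\qquad \|X\circ\iota-F\|_{C^4(D_n)}\le\omega\ell .$$
Fix a small $a_0>0$. Consider all pairs $(F,\omega)$ with $a,\omega\le a_0$ such that $(\Sigma,x)$ is $(\omega,1)$-close to $F$. Over these pairs define
$$\delta(x)=\inf\omega,\qquad s(x)=\inf(a+\sqrt\omega),$$
with $\inf\emptyset=\infty$. So $\delta$ measures the distance from all models and $s$ the distance from elastica cylinders. Clearly $\delta\le s^2$.

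For a complete non-planar $\Sigma$ we use two length scales:
$$\lambda(x)=\inf_y\big(d(x,y)+|A(y)|^{-1}\big),\qquad \rho=(|\nabla h|^2+h^4)^{-1/4}.$$
The function $\lambda$ is positive and 1-Lipschitz, and $|\nabla^jA|\le C_j\lambda^{-1-j}$. On $F_{\mathbf a}$,
$$\rho^{-4}=\alpha^4\Big[(1+a_3u/\alpha)^2\big(u'^2+(\alpha'/\alpha)^2u^2\big)+u^4\Big],\tag{4.6}$$
which equals $1$ when $\mathbf a=0$. So wherever $s$ is small,
$$C^{-1}\rho\le\lambda\le C\rho,\qquad|\nabla\rho|\le Cs.\tag{4.7}$$
Write $B_n(x)=B(x,n\rho(x))$.

**Lemma 4.** *Suppose $(\Sigma,x)$ is $(\omega,\frac12)$-close to models $F$ and $F'$, with $\omega,a,a'$ small. Normalize $S=\mathrm{Id}$ for $F$. After reflecting the coordinates of $F'$ if necessary, the parameters of the two models can be chosen to differ by at most $C\omega$.*

*Proof.* Both scales are close to $\rho(x)$. As $\omega,a,a'\to0$, the two models subconverge to parametrizations of the same pointed elastica cylinder. These agree up to reflections of $\sigma$ and $\tau$, so the parameters may be assumed close.

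Consider the map sending the parameters to the base point and the local normal graph function. By (4.3) its differential is injective at $\mathbf a=0$. So it is locally bi-Lipschitz onto its image. ∎

**Lemma 5.** *There is an exponent $p$ with the following property. Let $n\ge2$. Suppose $s\le cn^{-p}$ and $\delta\le\omega$ on $B_{10n}(x)$, where $0<\omega\le c^2n^{-2p}$. Let $(\Sigma,x)$ be $(2\omega,1)$-close to a model $F$ of scale $1$. Then:*

1. *$\Sigma$ contains a normal graph over $F|_{D_{2n}}$ through $x$, whose graph function satisfies $\|w\|_{C^j}\le C_jn^3\omega$;*
2. *$(\Sigma,x)$ is $(Cn^p\omega,n)$-close to $F$ through a conformal embedding $\iota$.*

*Proof.* By Lemma 4, $F$ has $a\le Ccn^{-p}$. Move along a ray of $D_{3n}$ in steps of length $\frac14$. At each new point of $\Sigma$ choose a $(2\omega,1)$-close model.

By Lemma 4, its parameters differ by at most $C\omega$ from those of the translated previous model. By (4.1), the two maps differ by at most $Cn^2\omega$ in $C^4(D_{4n})$. Summing over $O(n)$ steps shows that the normal graph continues along every ray, with size at most $Cn^3\omega$.

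The function $w$ solves a linear elliptic equation, namely the difference of two Willmore equations. Interior estimates give part 1.

The Beltrami coefficient of the normal graph parametrization is $O(n^3\omega)$ in $C^6$. Rescale to a fixed disc and solve the Beltrami equation with Schauder estimates. This costs a fixed power of $n$ and gives part 2. ∎

## 5. Rigidity of wrinkled regions

In this section $\Sigma$ is a complete Willmore graph. The first lemma says that $\mu$ controls the distance from the models.

**Lemma 6.** *There is $n_0$ such that, if $s\le1/n_0$ on $B=B_{n_0}(x)$, then*
$$\delta(x)\le\tfrac12\sup_B\delta+n_0\sqrt{\rho(x)\,\mu(B)} .$$

*Proof.* Take counterexamples $(\Sigma_j,x_j)$ with $n_0=j$, and put $\omega_j=\delta(x_j)>0$. Choose $(2\omega_j,1)$-close models, normalized by similarities so that they converge to (1.1).

By Lemma 5, the functions $w_j/\omega_j$ subconverge to a solution $w$ of the linearized Willmore equation on $\mathbb R^2$. It grows at most polynomially, together with its derivatives.

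On the nodal lines of $\Sigma_j$ we have $|\nabla h|\ge c$ and $|\nabla v|^2=\frac12|A|^2(1-v^2)$. Since $v\ge0$ has bounded Hessian, $|\nabla v|^2\le Cv$. Hence $|A|^2\le Cv$ on these lines.

So the integral of $|A|^2$ along the nodal lines is locally $o(\omega_j^2)$. The models have $A=0$ on their nodal lines, and their components $A_{\sigma\tau},A_{\tau\tau}$ vanish there to second order. Linearizing these two components gives
$$w_{\sigma\tau}=w_{\tau\tau}=0\qquad\text{for }\sigma\in P\mathbb Z.\tag{5.1}$$

We claim that the polynomially growing solutions satisfying (5.1) form a space of dimension at most eight. By analyticity it suffices to work on the strip $0\le\sigma\le P$.

On (1.1) we have $Y_3\equiv0$. Using $\dot\nu=-\nabla w$ and $\dot h=-\frac12\Delta w-2u^2w$, the variation of $Y_3$ is
$$Jw=\tfrac12u\,\Delta w-u'w_\sigma+u^3w .$$
Linearizing (2.1) gives $(\Delta+2u^2)Jw=0$.

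By (5.1), $Jw_\tau$ vanishes on the boundary of the strip. The operator $-\partial_\sigma^2-2u^2$ on $(0,P)$ has lowest Dirichlet eigenvalue $0$, with eigenfunction $u$. Separation of variables and polynomial growth give
$$Jw_\tau=(c_0+c_1\tau)u .$$

A direct computation gives
$$J(u^2\theta)=\tfrac12u\,\big[\operatorname{div}(u^2\nabla\theta)-2\theta\big].$$
So $g=w_\tau+(c_0+c_1\tau)u^2$ solves $Jg=0$.

The function $g_\tau$ vanishes on the boundary of the strip. By the equation $Jg_\tau=0$, so does $g_{\sigma\tau}$. Hence $g_\tau=u^2\theta$, where $\theta$ is smooth, grows polynomially and solves $\operatorname{div}(u^2\nabla\theta)=2\theta$. Testing with $\theta e^{-|\tau|}$ and using $|u|\le1$ gives $\theta=0$.

So $g$ depends only on $\sigma$ and solves a second order ODE. Thus $w_\tau$ lies in a fixed space of dimension at most four. Solutions with $w_\tau=0$ solve a fourth order ODE. This proves the claim.

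The eight functions (4.3) satisfy (5.1), so $w$ lies in their span. Changing the parameters of the $j$th model by the corresponding multiple of $\omega_j$ gives $\delta(x_j)=o(\omega_j)$. This is a contradiction. ∎

The second lemma says that averages of $V$ are quadratically small. Call a function or vector field $\chi$ *slow* if it is compactly supported in $D_m$ and $|\partial^\beta\chi|\le C_\beta m^{-|\beta|}$ for all $\beta$. We regard $V$ as a 1-form.

**Lemma 7.** *There is an exponent $q$ with the following property. Let $m\geq2$. Suppose $(\Sigma,x)$ is $(\omega,m)$-close, through a conformal $\iota$, to a model of scale $1$, with $a\le c/m$ and $\omega\le c$. Then for every slow vector field $\xi$ and every $k$,*
$$\Big|\int_{D_m}(\iota^*V)(\xi)\,d\sigma\,d\tau\Big|\le C_k\,(m^{-k}+m^q\omega^2).$$

*Proof.* In this proof, exponents written $m^C$ do not depend on $k$.

After a rigid motion and a shift of $\sigma$, the model is $F_{\mathbf a}$ and the vertical direction is some unit vector $e$. With $Z=Y_e$ and flat derivatives, the integral equals
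$$-\int|h|\,(Z\operatorname{div}\xi+2\xi\cdot\nabla Z).$$

Write $Y=G(\mathsf y+U)$, where $G=e^{\sigma M_1+\tau M_2}$. Dilation by $m$ acts on $Y$ by $\operatorname{diag}(1,1,1,m^{-1},m)$. So (4.1) gives $|\partial^\beta G^{\pm1}|\le C_\beta m^{2-|\beta|}$. In particular $\|U\|_{C^2}\le Cm^C\omega$.

Let $h^0=\alpha u$. The difference $|h|-\operatorname{sgn}(u)h$ is $O(\omega)$. It is supported in $\{|h^0|\le C\omega\}$, a set of area $O(m^2\omega)$.

Now expand the integral using (4.5). Up to an error $O(m^C\omega^2)$ and factors $m^C$, it is a finite sum of terms of two kinds, with $\chi$ slow and $b$ bounded:
$$\int b(\sigma)\chi\quad(b\text{ antiperiodic}),\qquad \int b(\sigma)\,\chi\,\partial^\beta U_i\quad(b\text{ periodic},\ |\beta|\le1).$$
Terms of the first kind are $O(m^{-k})$ for every $k$, because $b$ has bounded antiperiodic primitives of all orders.

For the second kind, (4.4) gives $\mathcal LU=O(m^C\omega^2)$, where
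$$\mathcal LU=(\partial_\sigma+M_1)^2U+(\partial_\tau+M_2)^2U+2u^2U+4\langle M_2\mathsf y,(\partial_\tau+M_2)U\rangle\,\mathsf y .$$
The coefficients are periodic and independent of $\tau$. Let $\mathcal L_0$ be the ordinary differential operator obtained by deleting $\partial_\tau$.

We claim that $\mathcal L_0$ is invertible on periodic functions. It suffices to check this at $\mathbf a=0$. There the fourth component of $\mathcal L_0U=0$ reads
$$U_4''+6u^2U_4=0 .$$
This equation has the antiperiodic solution $u'$. So both its Floquet multipliers are $-1$, and $U_4=0$. The components $U_1,U_2,U_3$, and then $U_5$, solve $f''+2u^2f=0$. This equation has the antiperiodic solution $u$, so they vanish too. The claim follows.

Define
$$\Pi f(\sigma)=\sum_{j\in\mathbb Z}\int f(\sigma+jP,\tau)\,d\tau .$$
Then $\Pi\mathcal L=\mathcal L_0\Pi$. Moreover, for periodic matrices $b_1,b_2$,
$$\mathcal L(\chi U)=\chi\mathcal LU+2\operatorname{div}(U\nabla\chi)-U\Delta\chi+b_1\chi_\sigma U+b_2\chi_\tau U .$$
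Inverting $\mathcal L_0$ gives
$$\|\Pi(\chi U)\|_{H^2}\le C\sum_{1\le|\beta|\le2}\|\Pi(\partial^\beta\chi\;U)\|_{H^1}+Cm^C\omega^2\|\chi\|_\infty .$$
Apply this inequality repeatedly to the terms on the right. Each application gains a factor $m^{-1}$, so
$$\|\Pi(\chi U)\|_{H^2}\le C_k(m^{-k}+m^C\omega^2).$$
Since $\int bf=\int_0^Pb\,\Pi f$ for periodic $b$, this bounds the terms of the second kind. ∎

**Proposition 8.** *For every $k$ there is $n_k$ with the following property. If $n\ge n_k$ and $s\le1/n$ on $B_n(x)$, then $(\Sigma,x)$ is $(n^{-k},k)$-close to a model with $a\le C/n$, and $\rho(x)\,\mu(B_k(x))\le n^{-k}$.*

*Proof.* Normalize $\rho(x)=1$. Put $N=n^{1/(2p)}$, and let $m$ be the power of $N$ defined by $m^{q+2p}=N^{1/2}$.

Lemma 5 gives a conformal chart $\iota:D_N\to\Sigma$. On it, the conformal factor and $\rho$ are $1+o(1)$. Put $\mathfrak m(t)=\mu(\iota(D_t))$. By (2.3), $\mathfrak m(3N/4)\le CN^2$.

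Fix $j\in\mathbb N$ and $t\in[N/4,N/2]$. Let $\phi$ be a standard cutoff between $D_t$ and $D_{t+N/(16j)}$. Take a partition of unity $\chi_i$ at scale $m$, with centres $z_i$. Let $\omega_i$ be the supremum of $\delta$ on $B_{40m}(\iota(z_i))$.

Iterating Lemma 6 about $cm$ times gives
$$\omega_i^2\le C\mu\big(\iota(z_i+D_{100m})\big)+2^{-cm}.$$

Lemma 5 gives a conformal chart of radius $4m$ at $\iota(z_i)$, with error $Cm^p\omega_i$. Its transition map to $\iota$ is conformal, with derivative of modulus $1+o(1)$. By the Cauchy estimates, $N\chi_i\nabla\phi$ is slow in the new chart.

By (2.3) and Lemma 7, for every $l$,
$$2\,\mathfrak m(t)\le\sum_i\Big|\int_\Sigma\chi_iV\cdot\nabla\phi\Big|\le\frac{C_{j,l}}N\sum_i\big(m^{-l}+m^{q+2p}\omega_i^2\big).$$
The sums run over those $i$ for which $\chi_i\nabla\phi\not\equiv0$. The discs $z_i+D_{100m}$ have bounded overlap. Taking $l$ large, we obtain
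$$\mathfrak m(t)\le C_j\Big(N^{-1/2}\,\mathfrak m\big(t+\tfrac N{8j}\big)+N^{-j}\Big).$$

After $2j$ iterations, $\mathfrak m(N/4)\le C_jN^{2-j}$. Iterating Lemma 6 once more gives $\delta^2\le C_jN^{2-j}$ on $\iota(D_{N/8})$. Take $j$ large and apply Lemma 5. ∎

## 6. A lower bound for the flux

From now on, suppose that $\Sigma$ is a complete Willmore graph that is neither a plane nor an elastica cylinder. By analyticity, $s>0$ everywhere. Fix a small $s_0>0$ and define the *unwrinkled set*
$$\mathcal B=\{s\ge s_0\}.$$

**Lemma 9.** *For each $x\notin\mathcal B$ there is $y\in\mathcal B$ with $\lambda(y)\le C\lambda(x)$ and $d(x,y)\le C\lambda(x)s(x)^{-2}$.*

*Proof.* We define a successor $y$ of each $x\notin\mathcal B$. Write $s=s(x)$ and $n=s^{-1/2}$.

*Case 1: some $y\in B_n(x)$ has $s(y)>2s$.* Choose such a $y$ at nearly minimal distance from $x$. By (4.7) and the continuity of $\rho$ and $\lambda$,
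$$\rho(y)\le(1+C\sqrt s)\,\rho(x),\qquad\lambda(y)\le C\rho(x).$$

*Case 2: there is no such point.* Let $t$ be a large absolute constant, fixed before $s_0$. By Proposition 8, $(\Sigma,x)$ is $(s^{10},t+2)$-close to a model.

By Lemma 4, any other pair $(F',\omega')$ at a point of $\iota(D_{t+1})$ has
$$a'+\sqrt{\omega'}\ge a-C(\omega'+s^{10})+\sqrt{\omega'}\ge a-Cs^{10}.$$
So $|s(\cdot)-a|\le Cs^5$ on $\iota(D_{t+1})$.

Put $y=\iota(0,\pm t)$, with the sign of $a_2$. Then $\alpha(\pm t)\ge1+a^2t^2/2$. The bracket in (4.6) changes by only $O(a^2t)$ along this segment. For large $t$ we conclude that
$$\rho(y)\le(1-s^2)\rho(x),\qquad|s(y)-s|\le Cs^5,\qquad d(x,y)\le2t\rho(x).$$

Iterate until $\mathcal B$ is reached, and consider the steps that end outside $\mathcal B$. For a suitable $C_1$, the quantity $\rho\,e^{-C_1\sqrt s}$ does not increase in such a step. The quantity $\rho s^{-2}$ decreases by at least $c\,(\rho(x)+d(x,y))$.

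So the total length is at most $C\rho s^{-2}$, evaluated at the starting point. The chain therefore stays in a compact set, on which $\lambda$ is bounded below. By (4.7), each step lowers $\rho s^{-2}$ by a fixed amount, so the chain terminates. Its last point has the required properties. ∎

In particular $\mathcal B\ne\emptyset$. Define
$$r(x)=\inf_{y\in\mathcal B}\big(d(x,y)+\lambda(y)\big).$$
This function is 1-Lipschitz. It satisfies $r\ge\lambda$, with equality on $\mathcal B$. By Lemma 9,
$$s\le C\sqrt{\lambda/r}\qquad\text{off }\mathcal B.\tag{6.1}$$

**Proposition 10.** *There is $\Lambda\geq1$ such that $\mu\big(B(x,\Lambda r(x))\big)\ge\dfrac1{\Lambda r(x)}$ for all $x\in\Sigma$.*

*Proof.* It suffices to treat $x\in\mathcal B$. Normalize $\lambda(x)=1$ and fix a small $\eta>0$.

We claim there is $R$ such that
$$\lambda\ge\eta^2\text{ on }B(x,R)\quad\Longrightarrow\quad\mu(B(x,R))\ge1/R .$$
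Otherwise we obtain a limit in $\mathcal G$ with $\mu=0$. It is not a plane, because $\lambda(x)=1$. By Proposition 3 it is an elastica cylinder. Then $s\to0$ at the base points, contradicting $x\in\mathcal B$.

Suppose instead that $\lambda<\eta^2$ somewhere in $B(x,R)$. Then there is a geodesic segment in this ball, of length at most $R$, along which $\lambda$ passes from $\eta$ to $\eta^2$ and stays between these values.

If the segment misses $\mathcal B$, then by (4.7) it contains a point with $s\ge c\eta/R$. We apply Lemma 9 at that point. In either case we find $x'\in\mathcal B$ with
$$\lambda(x')\le C\eta\le\tfrac12,\qquad d(x,x')\le C(\eta,R).$$

Repeat the argument at $x'$. The distances are summable and $\lambda$ is locally bounded below, so the process stops. It stops within bounded distance of $x$, at a point with $\lambda\le1$ to which the claim applies. ∎

## 7. Proof of Theorem 1

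Put
$$v_*(x)=\lambda(x)^{-2}\int_{B(x,\lambda(x)/4)}v .$$
This function is bounded. Fubini's theorem and (2.2) give
$$\int_{B(y,t)}v_*\le Ct^2\qquad\text{for }t\ge\lambda(y).\tag{7.1}$$

The function $v$ solves the linearized Willmore equation. By interior estimates, $v+\lambda|\nabla v|\le Cv_*(x)$ on $B(x,\lambda(x)/8)$. Also $|K|\le|A|^2$ and $|K|\sqrt{1-v^2}\le|A||\nabla v|$. Hence
$$|K|\le Cv_*(x)\lambda(x)^{-2}\qquad\text{on }B(x,\lambda(x)/8).\tag{7.2}$$

We now remove the oscillations caused by the wrinkles, both from $V$ and from the metric.

**Lemma 11.** *There are smooth functions $\Theta$ and $\psi$ on $\Sigma$, with $\psi$ bounded, such that*
$$|V-\nabla^\perp\Theta|\le Cr^{-2},\qquad K-\Delta\psi\ge-Cv_*^{1/3}r^{-2}.$$

*Proof.* Let $\varepsilon=\lambda/r\le1$. Take a partition of unity $\chi_i$ subordinate to balls $B(x_i,\lambda(x_i)/100)$ of bounded overlap, with $|\nabla^j\chi_i|\le C\lambda^{-j}$ for $j\le2$. We shall set
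$$\Theta=\sum\chi_i\Theta_i,\qquad\psi=\sum\chi_i\psi_i .$$
Fix a small $\varepsilon_0$. If $\varepsilon(x_i)>\varepsilon_0$, put $\Theta_i=\psi_i=0$.

Suppose $\varepsilon=\varepsilon(x_i)\le\varepsilon_0$, and put $n=c\,\varepsilon^{-1/2}$. On $B_n(x_i)$ the function $r$ is comparable to $r(x_i)$, and $\lambda<r$. So this ball misses $\mathcal B$. By (4.7) and (6.1), $|\nabla\sqrt\rho|\le Cr^{-1/2}$ there. Hence $\rho$ is comparable to $\rho(x_i)$ and $s\le1/n$ on the ball.

By Proposition 8, $(\Sigma,x_i)$ is $(\varepsilon^{10},10P)$-close to a model, which we normalize to be $F_{\mathbf a}$. The corresponding region of $\Sigma$ has $\mu$-measure $O(\varepsilon^{10})$. Since $v$ is Lipschitz, $v=O(\varepsilon^5)$ on its nodal lines.

*Construction of $\Theta_i$.* The components of $Y^0$ span a space of dimension at most four. This space contains all functions $\beta(\tau)u(\sigma)$ with $\beta''=a^2\beta$. For $a>0$, this is because it contains $\alpha u$ and is invariant under translations and reflection of $\tau$. For $a=0$, it is because $Y^0_4=u$ and $Y_2^0=-\tau u$.

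A complementary subspace is spanned by $Y^0_1$ and $Y^0_5$. On it, evaluation at the nodal points $(0,0)$ and $(P,0)$ is uniformly invertible, as one checks at $\mathbf a=0$.

Let $Z$ be the component of $Y$ in the vertical direction. It equals $v$ on the nodal lines. Therefore $Z=\beta(\tau)u+O(\varepsilon^5)$ in $C^1$, for some bounded $\beta$ as above. As a 1-form,
$$V=\mathfrak w\,u|u|\,d\tau+O(\varepsilon^5),\qquad\mathfrak w=\beta\alpha'-\alpha\beta' ,$$
and $\mathfrak w$ is constant.

Let $\Theta_i$ be $\pm\mathfrak w$ times the antiperiodic primitive of $u|u|$. Choose the sign so that $V=\nabla^\perp\Theta_i+O(\varepsilon^5)$.

If two supports meet, then $\Theta_i-\Theta_j$ is constant up to $O(\varepsilon^5)$ on a region meeting two consecutive nodal lines. Each function takes opposite values on these lines, up to the same error. So $\Theta_i-\Theta_j=O(\varepsilon^5)$.

This gives $|V-\nabla^\perp\Theta|\le C\varepsilon^5\lambda^{-2}$ where $\varepsilon\le c\varepsilon_0$. Elsewhere the trivial bound $C\lambda^{-2}$ suffices.

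*Construction of $\psi_i$.* If $|a_3|>\varepsilon^4$, put $\psi_i=\log(1+a_3u/\alpha)$. Otherwise put $\psi_i=0$.

In the first case, $e^{2\psi_i}$ times the model metric is $\alpha^{-2}(d\sigma^2+d\tau^2)$. This metric has curvature $a_3^2\ge0$. In the second case $K=O(\varepsilon^4)$, by (4.2). So $K-\Delta\psi_i\ge-C\varepsilon^4$ in both cases.

By Lemma 4, $\psi_i-\psi_j=O(\varepsilon^4)$ in $C^2$ on overlaps. By (4.2) and (7.2), $\|\psi_i\|_{C^2}\le Cv_*(x)$ for $x\in\operatorname{supp}\chi_i$.

Combining these bounds with (7.2), we get everywhere
$$K-\Delta\psi\ge-C\lambda^{-2}\min(v_*,\varepsilon^4)\ge-Cv_*^{1/2}r^{-2}\ge-Cv_*^{1/3}r^{-2}.\qquad∎$$

From here on, distances and areas refer to the complete metric $\bar g=e^{2\psi}g$. It is bi-Lipschitz to $g$. So Proposition 10 and (7.1) remain valid with other constants. The negative part of its curvature satisfies
$$\bar K^-\le Cv_*^{1/3}r^{-2}.$$
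In geodesic polar coordinates the Jacobian $\mathsf J$ solves $\mathsf J''=-\bar K\mathsf J$. Up to the cut point, therefore,
$$\mathsf J(t)\le t+\int_0^t(t-t')\,\bar K^-\mathsf J\,dt'.\tag{7.3}$$

Fix $o\in\Sigma$ and $R\ge r(o)$. Put $\zeta=(R-d(o,\cdot))_+$ and
$$\mathcal A=|B(o,R)|,\qquad\mathcal I=\int\zeta^3r^{-3},\qquad\mathcal M=\int\zeta^3\,d\mu .$$
We prove three inequalities.

**(a) $\mathcal M\le C\,\mathcal I^{2/3}\mathcal A^{1/3}$.**

Test $\operatorname{div}(V-\nabla^\perp\Theta)=2\mu$ with $\zeta^3$. This gives $\mathcal M\le C\int\zeta^2r^{-2}$. Now use Hölder's inequality.

**(b) $\mathcal A\le\pi R^2+C\,\mathcal I^{2/3}R^{2/3}$.**

Integrating (7.3) about $o$ gives $\mathcal A\le\pi R^2+\frac12\int\zeta^2\bar K^-$. Now use Hölder's inequality and (7.1).

**(c) $\mathcal I\le C(\mathcal M+\mathcal A)$.**

Outside the compact set $Q=\{\zeta\ge10\Lambda r\}$, the integrand of $\mathcal I$ is bounded. That part contributes at most $C\mathcal A$.

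Choose points $y_1,y_2,\dots\in Q$ successively, and write $r_i=r(y_i)$. Each $y_i$ minimizes $r$ subject to $B(y_i,\Lambda r_i)$ being disjoint from the balls already chosen. The process is finite. Put
$$\varrho(x)=\min_i\big(d(x,y_i)+r_i\big).$$
By construction, $\varrho\le3\Lambda r$ on $Q$.

Let $Q_i\subset Q$ be the set where the index $i$ attains the minimum. Let $U_i$ be the union of the minimizing segments from $y_i$ to points of $Q_i$. On $U_i$ we have $\varrho=d(\cdot,y_i)+r_i$.

We also have $\varrho\le Cr$ on $U_i$. Only points $x'\notin Q$ need checking. If $x'$ lies on the segment to $x\in Q_i$, then
$$10\Lambda r(x')>\zeta(x')\ge7\Lambda r(x)\ge\varrho(x').$$

Put $\mathcal I_i=\int_{U_i}\varrho^{-3}$. Multiply (7.3) by $(t+r_i)^{-3}$ and integrate over the segments that form $U_i$. This gives
$$\mathcal I_i\le\frac\pi{r_i}+\frac12\int_{U_i}\frac{\bar K^-}{\varrho}\le\frac\pi{r_i}+C\,\mathcal I_i^{2/3}\Big(\int_{U_i}v_*\varrho^{-3}\Big)^{1/3}.$$
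By (7.1) and a dyadic decomposition, the last integral is at most $C/r_i$. Hence $\mathcal I_i\le C/r_i$.

We have $\zeta\le2\zeta(y_i)$ on $Q_i$, and $\zeta\ge\frac12\zeta(y_i)$ on $B(y_i,\Lambda r_i)$. These balls are disjoint, so Proposition 10 gives
$$\int_Q\zeta^3r^{-3}\le C\sum_i\frac{\zeta(y_i)^3}{r_i}\le C\sum_i\int_{B(y_i,\Lambda r_i)}\zeta^3\,d\mu\le C\mathcal M .$$
This proves (c).

By (a), (c) and Young's inequality, $\mathcal I+\mathcal M\le C\mathcal A$. Then (b) gives $\mathcal A\le CR^2$. Consequently
$$\mu\big(B(o,R/2)\big)\le8R^{-3}\mathcal M\le C/R .$$
Letting $R\to\infty$ gives $\mu=0$, which contradicts Proposition 10. Theorem 1 is proved. ∎
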